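\documentclass{amsart}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Discrepancy in finite dimensional families]{Optimal lattice point discrepancy in finite dimensional families of convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $d\geq2$ we exhibit finite dimensional families of convex bodies with positive curvature, which can be taken semialgebraic, almost all of whose members satisfy
\[
\sum_{k\in\mathbb{Z}^{d}}\chi_{r\Omega-x}(k)-r^{d}|\Omega|=O\big(r^{(d-1)/2+\varepsilon}\big)\qquad(r\to+\infty).
\]
The exponent is best possible. In the plane this is the bound conjectured by Hardy for the disc. We prove it, uniformly in $x$, for almost every member of a family of ovals made of four polynomial arcs of a fixed degree. The main tool is a mean value theorem of Vinogradov type in which the number of equations does not depend on the number of variables.
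\end{abstract}

\maketitle

\section{Introduction}

For a convex body $\Omega$ in $\mathbb{R}^{d}$, a dilation $r\geq1$ and a translation $x$, the lattice point discrepancy is
\[
\mathcal{D}(r\Omega-x)=\sum_{k\in\mathbb{Z}^{d}}\chi_{r\Omega-x}(k)-r^{d}|\Omega|.
\]
When the boundary has positive curvature, various averages of this quantity have order $r^{(d-1)/2}$. Among them are the mixed norms studied by Colzani, Gariboldi and Gigante \cite{CGG}. The question behind such estimates is for which bodies the exponent $(d-1)/2$ is correct for \emph{all} large $r$. Here we prove that it is correct for almost every body in certain explicit families with finitely many parameters.

We describe a body by its support function $g(\xi)=\sup_{y\in\Omega}\xi\cdot y$. Let $\mathcal{H}$ be the space of real functions of class $C^{3d+2}$ on $\mathbb{R}^{d}\setminus\{0\}$ which are positively homogeneous of degree one. Call $g\in\mathcal{H}$ \emph{admissible} if $g>0$ and the Hessian of $g$ at every $\xi$ is positive definite on $\xi^{\perp}$. Such a $g$ is the support function of a convex body with positive Gaussian curvature and with the origin in its interior.

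We say that a finite dimensional subspace $\mathcal{V}\subset\mathcal{H}$ has \emph{order $m$} if $\mathbb{R}^{d}\setminus\{0\}$ is a finite union of cones, each having linearly independent linear forms $L_{1},\dots,L_{d}$ with integer coefficients such that:
\begin{itemize}
\item[(a)] $L_{b}(\xi)\geq c|\xi|$ on the cone, for some $c>0$ and $b=1,\dots,d$;
\item[(b)] for every homogeneous polynomial $P$ of degree $m$ and every $b$, the function $P/L_{b}^{m-1}$ agrees on the cone with an element of $\mathcal{V}$. If $d=2$, this is required only for $b=1$.
\end{itemize}
Examples are given in the next section. We denote Lebesgue measure on $\mathcal{V}$ by $df$.

\begin{theorem}\label{main}
For every $d\geq2$ there is $m_{0}$ with the following property. Let $\mathcal{V}$ have order $m\geq m_{0}$ and let $g_{0}\in\mathcal{H}$. Let $\mathcal{U}$ be the open set of those $f\in\mathcal{V}$ for which $g_{f}=g_{0}+f$ is admissible, and let $\Omega_{f}$ be the body with support function $g_{f}$.

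\noindent(1) For every compact $\mathcal{K}\subset\mathcal{U}$ and $\varepsilon>0$ there is $C$ such that, for all $x$ and $R\geq2$,
\[
\left\{\int_{\mathcal{K}}\sup_{R\leq r\leq2R}|\mathcal{D}(r\Omega_{f}-x)|^{2}\,df\right\}^{1/2}\leq CR^{(d-1)/2+\varepsilon}.
\]
(2) For every $x$, almost every $f\in\mathcal{U}$ satisfies, for all $\varepsilon>0$,
\[
\mathcal{D}(r\Omega_{f}-x)=O\big(r^{(d-1)/2+\varepsilon}\big)\qquad(r\to+\infty).
\]
(3) If $d=2$, then (1) and (2) hold with $\sup_{x}|\mathcal{D}(r\Omega_{f}-x)|$ in place of $\mathcal{D}(r\Omega_{f}-x)$.
\end{theorem}

The point is that $m_{0}$ does not depend on $\varepsilon$. Hence the optimal exponent is attained by bodies defined by finitely many polynomial inequalities.

\begin{corollary}\label{cor}
(1) Let $m$ exceed an absolute constant. Then the ovals of Example \ref{arcs}, bounded by four polynomial arcs of degree at most $m$, form a nonempty open subset of a vector space, and almost every one of them satisfies $\sup_{x}|\mathcal{D}(r\Omega-x)|=O(r^{1/2+\varepsilon})$ for all $\varepsilon>0$.

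\noindent(2) For every $d\geq2$ and every finite $s$ there are semialgebraic convex bodies in $\mathbb{R}^{d}$, arbitrarily close to the ball, with boundary of class $C^{s}$ and positive curvature, such that $\mathcal{D}(r\Omega)=O(r^{(d-1)/2+\varepsilon})$ for all $\varepsilon>0$.
\end{corollary}

The difficulty lies in the low frequencies of the discrepancy. To control the frequencies of size $N$ for all $r$ of size $R$, one uses a moment in $f$ of order about $\log R/\log N$. This order is unbounded, while the number of parameters is fixed. The following theorem supplies the necessary moments.

\begin{theorem}\label{mean}
For every $0<\eta<1$ there are integers $m$ and $k_{0}$ such that, for every $k\geq k_{0}$, the system
\begin{equation}\label{system}
\left|\sum_{i=1}^{k}\frac{p_{i}^{j}}{q_{i}^{j-1}}-\sum_{i=k+1}^{2k}\frac{p_{i}^{j}}{q_{i}^{j-1}}\right|\leq N^{-\eta k},\qquad j=0,1,\dots,m,
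\end{equation}
has at most $C(\eta,k)N^{(2+\eta)k}$ solutions in integers $1\leq p_{i},q_{i}\leq N$.
\end{theorem}

There are at least $N^{2k}$ diagonal solutions. Thus a fixed number of inequalities forces nearly diagonal behaviour in arbitrarily many variables, with a precision whose exponent is only linear in $k$. For comparison, Vinogradov's system of degree $m$ has diagonal behaviour only for $k\leq m(m+1)/2$; see \cite{BDG}.

\section{Previous results}

We recall the results closest to ours, and refer to \cite{IKKN} for the history of the subject.

Hardy \cite{Hardy} suggested the bound $O(r^{1/2+\varepsilon})$ for the disc. Huxley \cite{Huxley} obtained the exponent $131/208$ for smooth ovals, and the disc has since been treated in \cite{LY} and \cite{CGZZ}. For smooth bodies with positive curvature in $\mathbb{R}^{d}$, Hlawka \cite{Hlawka} proved that $\mathcal{D}(r\Omega)$ is $O(r^{d-2+2/(d+1)})$ and is not $o(r^{(d-1)/2})$. See Guo \cite{Guo} for a better upper bound. For the ball in $\mathbb{R}^{3}$, Bellotti and Kerr \cite{BK} have reached the exponent $55/42$. In dimension $d\geq4$ the ball has exponent $d-2$, so that there the exceptional set in Theorem \ref{main} cannot be removed.

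For typical bodies, Jarn\'ik \cite{Jarnik} proved the bound $O(r^{d/2+\varepsilon})$ for almost every ellipsoid with axes parallel to the coordinate axes. A theorem of Schmidt \cite{Schmidt} gives the same bound for almost every linear image of a given body. G\"otze \cite{Gotze} conjectured that almost every ellipsoid has exponent $(d-1)/2$.

This exponent is known in the mean. Kendall \cite{Kendall} obtained it by averaging over translations, and Petridis and Toth \cite{PT} and Kelmer \cite{Kelmer} by averaging over lattices. In \cite{CGG} it is obtained for $L^{p}$ norms in $x$ of $L^{2}$ means in $r$, up to a critical index $p$. Estimates of this kind allow exceptional radii, whereas in Theorem \ref{main} the supremum over $r$ is inside the integral.

The closest pointwise result is due to Popov \cite{Popov}, who obtained the exponent $1/2$ for the region under a parabola; see also \cite{CP}. It rests on quadratic exponential sums. The parabola is the case $m=2$ of the arcs in our first example.

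\begin{example}\label{arcs}
Let $d=2$. Let $\mathcal{V}_{m}$ consist of the $g\in\mathcal{H}$ which have the form $\xi_{1}P(\xi_{2}/\xi_{1})$ on each of the cones $\pm\xi_{1}\geq|\xi_{2}|$, and the form $\xi_{2}P(\xi_{1}/\xi_{2})$ on each of the cones $\pm\xi_{2}\geq|\xi_{1}|$, with four polynomials $P$ of degree at most $m$. If $g$ is admissible, the boundary of the body is parametrized by $\nabla g$. Up to the order of the coordinates, it consists of four arcs
\[
\theta\mapsto\big(P(\theta)-\theta P'(\theta),\,P'(\theta)\big),\qquad-1\leq\theta\leq1.
\]
Membership in $C^{8}$ imposes nine linear conditions at each junction. If $m\geq17$, any polynomial on one cone extends to an element of $\mathcal{V}_{m}$: take zero on the opposite cone and Hermite interpolants on the other two. Hence $\mathcal{V}_{m}$ has order $m$. On the cone $\xi_{1}\geq|\xi_{2}|$ one can take $L_{1}=\xi_{1}$ and $L_{2}=2\xi_{1}+\xi_{2}$, and similarly on the others.
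\end{example}

\begin{example}\label{cutoffs}
Let $d\geq2$, and take $2d-1$ linear forms with integer coefficients, any $d$ of which are independent. There is $c>0$ such that, at each $\xi$, at least $d$ of them satisfy $|L(\xi)|\geq2c|\xi|$. Let $\psi\in C^{3d+2}(\mathbb{R})$ vanish on $[-c,c]$ and equal $1$ outside $(-2c,2c)$. Consider the functions
\[
\psi\big(L(\xi)/|\xi|\big)\,P(\xi)/L(\xi)^{m-1},
\]
where $L$ is one of the chosen forms and $P$ is homogeneous of degree $m$. They span a space of order $m$, the cones being those on which $d$ of the forms, with suitable signs, are at least $2c|\xi|$. So every smooth body with positive curvature acquires the optimal exponent after almost every small perturbation from one fixed finite dimensional space.
\end{example}

\section{Proofs of theorems and corollary}

We first deduce Theorem \ref{main} and the corollary from Theorem \ref{mean}, and then prove the latter. We write $e(t)=\exp(2\pi it)$ and $t_{+}=\max\{t,0\}$.

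Fix a closed ball $U\subset\mathcal{V}$ whose double $2U$ lies in $\mathcal{U}$. An \emph{amplitude} is a function of $f\in2U$ and of other variables which is smooth in $f$, each $f$-derivative of order zero or more being uniformly bounded.

\begin{lemma}\label{asymptotic}
There are amplitudes $a_{j},b_{j}$ such that, for $f\in2U$ and $|\xi|\geq1$,
\[
\widehat{\chi}_{\Omega_{f}}(\xi)=\sum_{j=0}^{d-1}\frac{a_{j}(\xi,f)e(-g_{f}(\xi))+b_{j}(\xi,f)e(g_{f}(-\xi))}{|\xi|^{(d+1)/2+j}}+O\big(|\xi|^{-d-1}\big).
\]
\end{lemma}

\begin{proof}
This is the expansion of \cite{Hlawka}; we check the dependence on $f$. By the divergence theorem, $|\xi|\widehat{\chi}_{\Omega_{f}}(\xi)$ is an oscillatory integral over the boundary. Parametrize the boundary by $\nabla g_{f}$ on the unit sphere. The phase is of class $C^{3d+1}$, the density is of class $C^{3d}$, and the only critical points are $\pm\xi/|\xi|$, which are nondegenerate. Stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Hormander} expands this integral with a uniform error $O(|\xi|^{-d})$. The coefficients are smooth functions of finitely many derivatives of $g_{f}$ at the critical points, and these derivatives are affine in $f$.
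\end{proof}

We are led to sums
\begin{equation}\label{F}
F(f,r,x)=\sum_{n\in\mathcal{N}}c(n,f)\,e(rg_{f}(n)-n\cdot x).
\end{equation}
Here $c$ is an amplitude, and $\mathcal{N}$ is a set of integer points in one of the cones, with $N/2<\max_{b}L_{b}(n)\leq N$. Thus every $L_{b}(n)$ is a positive integer comparable with $N$, and the \emph{slope}
\[
\theta(n)=\big(L_{2}(n)/L_{1}(n),\dots,L_{d}(n)/L_{1}(n)\big)
\]
lies in a fixed bounded set. For a function $G(f,r,x)$, let $G^{*}$ be the supremum of $|G|$ over $R/2\leq r\leq3R$, and also over $x$ if $d=2$.

\begin{lemma}\label{reduction}
Let $R\geq2$ and $0<\varepsilon<1/2$. There are $O(\log R)$ sums \eqref{F}, with $1\leq N\leq CR^{(d-1)/2+\varepsilon}$, such that for $f\in U$ and $R\leq r\leq2R$,
\[
|\mathcal{D}(r\Omega_{f}-x)|\leq CR^{(d-1)/2}\Big(1+\sum_{F}N^{-(d+1)/2}F^{*}\Big).
\]
\end{lemma}

\begin{proof}
Let $\varphi\geq0$ be smooth and radial, with integral one and with support inside all the $\Omega_{f}$. Put $\delta=R^{-(d-1)/2}$ and $\varphi_{\delta}(y)=\delta^{-d}\varphi(y/\delta)$. By convexity,
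\[
\varphi_{\delta}*\chi_{(r-\delta)\Omega_{f}}\leq\chi_{r\Omega_{f}}\leq\varphi_{\delta}*\chi_{(r+\delta)\Omega_{f}}.
\]
Poisson summation then gives
\[
|\mathcal{D}(r\Omega_{f}-x)|\leq CR^{d-1}\delta+\max_{t=r\pm\delta}\Big|t^{d}\sum_{n\neq0}\widehat{\varphi}(\delta n)\widehat{\chi}_{\Omega_{f}}(tn)e(n\cdot x)\Big|.
\]
The terms with $|n|>R^{\varepsilon}/\delta$ contribute $O(1)$, and so does the error in Lemma \ref{asymptotic}. Conjugate the sums containing $a_{j}$, and replace $n$ by $-n$ in those containing $b_{j}$. Finally assign each $n$ to one cone and split dyadically.
\end{proof}

For subsets $\mathcal{N}_{1},\dots,\mathcal{N}_{k}$ of $\mathcal{N}$, let $J$ be the number of choices of $n_{i},n_{i}'\in\mathcal{N}_{i}$ such that
\begin{equation}\label{J}
\Big|\sum_{i=1}^{k}\Phi(n_{i})-\sum_{i=1}^{k}\Phi(n_{i}')\Big|\leq\frac{1}{R}
\end{equation}
for all $\Phi=P/L_{b}^{m-1}$, where $P$ is a monomial of degree $m$ in $L_{1},\dots,L_{d}$ and $b$ is as in condition (b).

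\begin{lemma}\label{orthogonality}
Let $F$ be as in Lemma \ref{reduction}, let $F_{i}$ be its part over $\mathcal{N}_{i}$, and let $G=F_{1}\cdots F_{k}$. Suppose that the slopes of all points of all the $\mathcal{N}_{i}$ lie in a set of diameter $O(\alpha)$, where $N^{-1/2}\leq\alpha\leq1$. Then
\[
\int_{U}(G^{*})^{2}df\leq CvRJ,\qquad v=\begin{cases}N&\text{if }d\geq3,\\ N^{3}\alpha^{3}&\text{if }d=2.\end{cases}
\]
\end{lemma}

\begin{proof}
We may assume that no $\mathcal{N}_{i}$ is empty, so that $J\geq1$. To $\mathbf{n}=(n_{1},\dots,n_{k})$ associate the functional $T_{\mathbf{n}}(f)=\sum f(n_{i})$ on $\mathcal{V}$. Insert a smooth cutoff supported in $2U$ and integrate by parts in $f$. For $r\geq R/4$ and every $x$, this gives
\[
\int_{U}|G|^{2}df\leq C\sum_{\mathbf{n},\mathbf{n}'}\big(1+R|T_{\mathbf{n}}-T_{\mathbf{n}'}|\big)^{-\dim\mathcal{V}-1}.
\]
Divide $\mathcal{V}^{*}$ into cubes of side $c/R$, with $c$ small, and let $\mu$ be the number of $\mathbf{n}$ with $T_{\mathbf{n}}$ in a given cube. Since $2\mu\mu'\leq\mu^{2}+\mu'^{2}$, the last sum is at most $C\sum\mu^{2}\leq CJ$.

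It remains to pass to the supremum. Suppose that the frequencies of a trigonometric polynomial $G$ lie in a parallelepiped of volume $O(v)$, centred at the origin and containing the unit ball. Then $G$ is reproduced by convolution with a rescaled Schwartz function, and the Cauchy--Schwarz inequality gives, for every $M$,
\[
|G|^{2}\leq C_{M}\,v\,|G|^{2}*(1+|\cdot|)^{-M}.
\]
If $d\geq3$ we use this in the variable $r$, where the frequencies are $O(N)$. If $d=2$ we use it in $(r,x)$, and by periodicity we need only $x\in[0,1]^{2}$. Write $g_{f}=L_{1}\Gamma(L_{2}/L_{1})$ and let $\theta_{0}$ be one of the slopes. On the $\mathcal{N}_{i}$ the quantities
\[
L_{1},\qquad L_{2}-\theta_{0}L_{1},\qquad g_{f}-\Gamma(\theta_{0})L_{1}-\Gamma'(\theta_{0})(L_{2}-\theta_{0}L_{1})
\]
are $O(N)$, $O(N\alpha)$ and $O(N\alpha^{2})$. As $N\alpha^{2}\geq1$, this provides the parallelepiped. In both cases the part of the convolution with $r\notin[R/4,4R]$ is $O(1)$ when $M$ is large. Integration in $f$ completes the proof.
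\end{proof}

When $k$ is bounded and the slopes are separated, $J$ can be estimated directly.

\begin{lemma}\label{separated}
Let $Q\subset\mathbb{R}^{d-1}$ be a cube of side $\alpha$, with $N^{-1/2}\leq\alpha\leq1$. Let $Q_{1},\dots,Q_{k}$ be subcubes whose projections on one coordinate axis are at mutual distance at least $\alpha/B$. Let $\mathcal{N}_{i}=\{n\in\mathcal{N}:\theta(n)\in Q_{i}\}$. If $2k\leq m$, then
\[
J\leq C_{B}(N^{d}\alpha^{d-1})^{k}\prod_{j=0}^{2k-1}\Big(1+\frac{1}{R\alpha^{j}}\Big)\prod_{j=0}^{k-1}\Big(1+\frac{1}{R\alpha^{j}}\Big)^{d-2}.
\]
\end{lemma}

\begin{proof}
Say the axis is that of $L_{2}/L_{1}$, and $Q$ projects onto $[\theta_{0},\theta_{0}+\alpha]$. We may assume that $\theta_{0}$ is bounded. Put $\kappa=L_{1}/N$ and $\phi=(L_{2}/L_{1}-\theta_{0})/\alpha$, and write $\kappa_{i},\phi_{i}$ for their values at $n_{i}$. There are $O((N^{d}\alpha^{d-1})^{k})$ choices of the $n_{i}'$. Fix one. By \eqref{J}, the moment $\sum_{i}\kappa_{i}\phi_{i}^{j}$ is then confined to an interval of length $C/(NR\alpha^{j})$, for $0\leq j<2k$.

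Suppose that the moments of two systems $(\kappa_{i},\phi_{i})$ and $(\tilde{\kappa}_{i},\tilde{\phi}_{i})$ differ by at most $\beta$. The polynomial $\Pi(\phi)=\prod_{l\neq i}(\phi-\phi_{l})(\phi-\tilde{\phi}_{l})$ is bounded away from zero at $\phi_{i}$ and $\tilde{\phi}_{i}$. Testing the two systems against $(\phi-\tilde{\phi}_{i})\Pi(\phi)$ gives $\phi_{i}-\tilde{\phi}_{i}=O(\beta)$. Testing against $\Pi$ then gives $\kappa_{i}-\tilde{\kappa}_{i}=O(\beta)$. Hence different choices of the integers $L_{1}(n_{i}),L_{2}(n_{i})$ have moment vectors at distance at least $c/N$. The number of choices is therefore bounded by a constant times the first product.

Fix these integers and let $b\geq3$. By \eqref{J}, for $0\leq j<k$ the sum $\sum_{i}L_{b}(n_{i})\phi_{i}^{j}$ is confined to an interval of length $C/(R\alpha^{j})$. The Vandermonde matrix $(\phi_{i}^{j})$ has bounded inverse, and the $L_{b}(n_{i})$ are integers. This gives the second product.
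\end{proof}

With $R=N^{\rho}$ and $\alpha=N^{-a}$, the two products together have order $N^{\Delta(k)}$, where
\[
\Delta(k)=\sum_{j=0}^{2k-1}(aj-\rho)_{+}+(d-2)\sum_{j=0}^{k-1}(aj-\rho)_{+}.
\]
Moreover,
\begin{equation}\label{balance}
\alpha^{-(d-1)}\,vR\,(N^{d}\alpha^{d-1})^{k}=N^{(d+1)k-\Sigma(k)},
\end{equation}
where
\[
\Sigma(k)=\begin{cases}(k-1)(1+(d-1)a)-\rho&\text{if }d\geq3,\\ k-3+(k+2)a-\rho&\text{if }d=2.\end{cases}
\]

\begin{lemma}\label{numbers}
Let $\rho\geq2/(d-1)$ and $0\leq a\leq1/2$. Let $k$ be the least positive integer with $\Sigma(k)\geq0$. Then $k\leq\rho+4$ and $\Delta(k)\leq\Sigma(k)$.
\end{lemma}

\begin{proof}
The bound on $k$ is clear. If $\rho\geq(2k-3)a$, only $j=2k-2$ and $j=2k-1$ can contribute to $\Delta(k)$, and so
\begin{equation}\label{two}
\Delta(k)\leq(2ka-\rho)_{+}.
\end{equation}

Let $d\geq3$. Then $k\geq2$, and $\Sigma(l)\geq4(l-1)a-\rho$ for $l\geq1$. Thus $\Sigma(k)\geq(2ka-\rho)_{+}$. If $k\geq3$, then $\Sigma(k-1)<0$ gives $\rho\geq(2k-3)a$, and \eqref{two} applies. It also applies if $k=2$ and $\rho\geq a$. If $k=2$ and $\rho<a$, then $\Sigma(2)-\Delta(2)=1+d\rho-5a>0$.

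Let $d=2$. Then $k\geq3$, and $\Sigma(l)\geq(3l-4)a-\rho$ for $l\geq3$. If $k\geq4$, we again have $\rho\geq(2k-3)a$ and $\Sigma(k)\geq(2ka-\rho)_{+}$. If $k=3$, then $\rho\geq2\geq4a$, and $\Delta(3)=5a-\rho=\Sigma(3)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m_{1}$ and $k_{0}\geq4d$ be given by Theorem \ref{mean} with $\eta=1/(2d)$. Put
\[
\rho_{0}=\eta k_{0},\qquad k_{1}=\lceil\rho_{0}\rceil+4,\qquad m_{0}=\max\{m_{1},2k_{1}\}.
\]
We show that every sum in Lemma \ref{reduction} satisfies
\begin{equation}\label{goal}
\|F^{*}\|_{L^{2}(U)}\leq CN^{(d+1)/2}R^{O(\varepsilon)},
\end{equation}
where the constant in the exponent depends only on $d$. We may assume that $R$ is large. If $N\leq R^{\varepsilon}$, the trivial bound $CN^{d}$ suffices. Otherwise write $R=N^{\rho}$, so that $2/(d-1)-O(\varepsilon)\leq\rho\leq1/\varepsilon$.

\emph{Case $\rho\geq\rho_{0}$.} Let $k=\lfloor\rho/\eta\rfloor$. Then $k\geq k_{0}$, and $k$ is bounded in terms of $\varepsilon$ and $d$. Take every $\mathcal{N}_{i}$ equal to $\mathcal{N}$. A solution of \eqref{J} is determined by the $d$ vectors $X_{b}=(L_{b}(n_{i}),L_{b}(n_{i}'))_{i\leq k}$. Since $1/R\leq N^{-\eta k}$, the pair $(X_{1},X_{2})$ solves \eqref{system} with $q=L_{1}$ and $p=L_{2}$. If $d\geq3$, so does every pair $(X_{b},X_{b+1})$, with indices modulo $d$.

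Shearer's inequality \cite{CGFS} implies that the square of the cardinality of a finite subset of a $d$-fold product is at most the product of the cardinalities of its $d$ projections on cyclically consecutive pairs of factors. Hence, in every dimension,
\[
J\leq CN^{(2+\eta)kd/2}=CN^{(d+1/4)k}.
\]
Since $\rho\leq(k+1)/4$ and $k\geq8$, Lemma \ref{orthogonality} with $\alpha=1$ gives
\[
\int_{U}(F^{*})^{2k}df\leq CN^{3+\rho+(d+1/4)k}\leq CN^{(d+1)k}.
\]
This implies \eqref{goal}.

\emph{Case $\rho<\rho_{0}$.} We use the decomposition of Bourgain and Guth \cite{BG}. Partition a region containing the slopes into $O(1)$ unit cubes. Subdivide each cube repeatedly into $B^{d-1}$ equal children, stopping when the side falls below $N^{-1/2}$. Let $F_{Q}$ be the part of $F$ with slopes in $Q$. In the last generation $|F_{Q}|\leq CN^{(d+1)/2}$, by counting terms. To each earlier generation, of side $N^{-a}$, attach the integer $k\leq k_{1}$ given by Lemma \ref{numbers} for $a$ and $\max\{\rho,2/(d-1)\}$.

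Fix $(f,r,x)$, and call a child $Q'$ of $Q$ large if $|F_{Q'}|\geq|F_{Q}|/(2B^{d-1})$. If there are at most $(2k_{1})^{d-1}$ large children, one of them satisfies $|F_{Q}|\leq2(2k_{1})^{d-1}|F_{Q'}|$. Otherwise the large children have more than $2k_{1}$ different projections on some axis. Then $k$ of them are separated as in Lemma \ref{separated}, and
\[
|F_{Q}|\leq2B^{d-1}|F_{Q_{1}}\cdots F_{Q_{k}}|^{1/k}.
\]
Iterate the first alternative as long as it occurs. If $B$ is large in terms of $\varepsilon$ and $d$, we obtain
\[
F^{*}\leq CN^{\varepsilon}\Big(N^{(d+1)/2}+\sum_{a}\Big(\sum\big((F_{Q_{1}}\cdots F_{Q_{k}})^{*}\big)^{2}\Big)^{1/(2k)}\Big).
\]
The outer sum is over $O(\log N)$ generations. The inner sum is over the $O(N^{a(d-1)})$ separated $k$-tuples of children of cubes of side $N^{-a}$. By Lemmas \ref{orthogonality} and \ref{separated} and by \eqref{balance}, its integral over $U$ is at most
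\[
CN^{(d+1)k+\Delta(k)-\Sigma(k)}.
\]
By Lemma \ref{numbers}, $\Delta(k)-\Sigma(k)\leq O(\varepsilon)$, since $\Delta$ and $\Sigma$ are Lipschitz in $\rho$. This proves \eqref{goal}.

Lemma \ref{reduction} and a finite covering of $\mathcal{K}$ now give (1). Divide the square of (1) by $R^{d-1+4\varepsilon}$ and sum over $R=2,4,8,\dots$. The resulting series of integrands converges almost everywhere on $\mathcal{K}$. Using countably many $\mathcal{K}$ and $\varepsilon$, we get (2). When $d=2$, the supremum over $x$ is included in $F^{*}$, which gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(1) Apply the theorem with $g_{0}=0$ and $\mathcal{V}=\mathcal{V}_{m}$. To see that $\mathcal{U}$ is not empty, approximate the restriction of $|\xi|$ to each side of the square $[-1,1]^{2}$ by a polynomial in the $C^{8}$ norm. A small correction of degree at most $17$ restores the exact derivatives of order at most $8$ at the endpoints. The homogeneous extension is admissible, and it lies in $\mathcal{V}_{m}$ for all large $m$.

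(2) Apply the theorem to Example \ref{cutoffs} with $g_{0}(\xi)=|\xi|$ and with $f$ small. Take $\psi$ piecewise polynomial and sufficiently differentiable. Then $g_{f}$ is semialgebraic, and by the Tarski--Seidenberg theorem so is $\Omega_{f}=\{y:\xi\cdot y\leq g_{f}(\xi)\text{ for all }\xi\neq0\}$.
\end{proof}

We turn to Theorem \ref{mean}, with notation independent of the above. The plan is as follows. An excess of solutions produces a graph with few vertices whose edges are the vectors $(p^{j}/q^{j-1})_{j}$. Along a walk with a fixed denominator $q$, the power sums of the numerators can take $N^{cm^{2}}$ values, while clearing that denominator costs only $N^{m}$. Joining many such walks gives too many vertices. This argument needs many edges at both ends of each edge, and an extremal choice of the graph will reduce matters to that situation.

Given $\eta$, put
\[
\gamma=\eta/3,\qquad\tau=\gamma^{2}/400.
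\]
Let $m$ be the least multiple of $4$ with $m\geq10^{6}\gamma^{-5}$, and let $k_{0}=\lceil6m/\eta\rceil$. Fix $k\geq k_{0}$ and put $\delta=N^{-\eta k}$. From now on $N$ tends to infinity along a sequence, which we may replace by a subsequence. Constants may depend on $\eta$ and $k$.

We keep track of cardinalities by their exponents, in the manner of the coarse dimension of \cite{Hrushovski}. A \emph{configuration} is a nonempty set $E$ depending on $N$, with $|E|\leq N^{O(1)}$, together with a fixed finite list of functions on $E$, called variables. It is \emph{regular} if, for every tuple $X$ of variables, including the empty tuple, there is a constant $t$ such that all nonempty fibres of $X$ have $N^{t+o(1)}$ elements, uniformly.

In a regular configuration $X$ takes $N^{[X]+o(1)}$ values, for a number $[X]$. Put $[X\mid Y]=[X,Y]-[Y]$. Then \emph{every} value of $Y$ occurs together with $N^{[X\mid Y]+o(1)}$ values of $X$. Consequently
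\[
[X,Y\mid Z]=[X\mid Z]+[Y\mid X,Z],
\]
and $[X\mid Y]\leq[X\mid Z]$ whenever $Y$ determines $Z$. The image of $E$ under a tuple of variables is regular, with the same brackets. A fibre of a variable is regular, with brackets conditioned on that variable.

\begin{lemma}\label{regular}
After passing to a subsequence, every configuration $E$ contains a regular one $E'$ with $|E'|=|E|N^{-o(1)}$. If $E$ was already regular for some of the variables, their brackets do not change.
\end{lemma}

\begin{proof}
Let there be $t$ tuples of variables. Classify the points of $E$ by the dyadic sizes of the $t$ fibres through them. Some class has at least $|E|/H$ points, where $H=(C\log N)^{t}$. The fibres of the $i$-th tuple which meet this class have sizes in some interval $[D_{i},2D_{i})$, so there are at most $|E|/D_{i}$ of them. Remove from the class, repeatedly, any such fibre which retains fewer than $D_{i}/(2tH)$ points. At most $|E|/(2H)$ points are removed in all. What remains is regular along a subsequence on which every $\log D_{i}/\log N$ converges.

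For the last assertion, the number of values of a tuple cannot increase, and it is at least $|E'|$ divided by the size of the largest fibre in $E$.
\end{proof}

The next lemma contains all the arithmetic. Its second step adapts the $p$-adic method of Linnik \cite{Linnik}; compare \cite{Wooley}. The comparison of denominators in the last step is familiar from work on sums of reciprocals, such as \cite{BGar}.

\begin{lemma}\label{walks}
Let $E$ be a regular configuration with variables $u,w\in\mathbb{R}^{m+1}$ and $q,p\in\{1,\dots,N\}$, and with $[u]\leq2k$. Suppose that there are a sign $\sigma$ and a positive integer $s\leq N$ such that every element of $E$ satisfies
\begin{equation}\label{edge}
w_{j}-u_{j}-\sigma\frac{p^{j}}{q^{j-1}}\in\frac{1}{s^{j-1}}\mathbb{Z}+[-2\delta,2\delta],\qquad1\leq j\leq m.
\end{equation}
Then
\[
[q\mid u]+\min\big\{[p\mid u,q],\,[p\mid w,q]\big\}\leq1+\gamma.
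\]
\end{lemma}

\begin{proof}
Suppose not, and put $a=[q\mid u]$. Then $\gamma<a\leq1$, and both terms of the minimum exceed $1+\gamma-a$.

\emph{Step 1: colours and walks.} Put $h=m/2$, an even number, and $S=\lfloor\gamma h/4\rfloor\geq\gamma h/5$. Fix a set $\mathcal{L}$ of $h^{3}$ primes in $(N^{1/h},2N^{1/h}]$. Add to the variables the integer $I=\lfloor p/N^{a}\rfloor$ and the residues of $p$ modulo these primes, and apply Lemma \ref{regular}. If $M$ is a product of at most $S$ distinct primes of $\mathcal{L}$, then
\[
[p\mid u,q,I,p\bmod M]\geq[p\mid u,q]-(1-a)-S/h>3\gamma/4.
\]
The same holds with $w$ in place of $u$.

Regard an element of $E$ as an edge from a left vertex $u$ to a right vertex $w$, with \emph{colour} $(q,I)$ and \emph{label} $p$. We have proved the following property for large $N$.
\begin{itemize}
\item[(P)] If some edge at a vertex has colour $(q,I)$ and label $p$, then the edges of that colour at that vertex carry at least $N^{3\gamma/4}$ different labels congruent to $p$ modulo $M$.
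\end{itemize}

A \emph{walk} is a sequence of $hS$ consecutive edges of one colour, starting at a left vertex. It ends at a left vertex. If its labels are $p_{1},p_{2},\dots$, its power sums are
\[
\omega_{j}=\sum_{i}(-1)^{i-1}p_{i}^{j},\qquad0\leq j\leq m.
\]
Here $\omega_{0}=0$. By \eqref{edge}, for $j\geq1$ the $j$-th coordinate of its displacement belongs to
\begin{equation}\label{displacement}
\sigma\frac{\omega_{j}}{q^{j-1}}+\frac{1}{s^{j-1}}\mathbb{Z}+O(\delta).
\end{equation}

\emph{Step 2: walks have many power sums.} We claim that the walks from a given left vertex, in any colour present there, produce at least
\[
\Lambda=\big\lfloor N^{\gamma^{2}m^{2}/50}\big\rfloor
\]
different vectors $\omega$.

We build walks in $S$ stages. Each stage uses labels in one residue class modulo some $M$, and this class is present at the vertex where the stage begins. Initially $M=1$. In a stage, take $h$ steps with distinct labels in the current class. At the vertex reached, select one more label $\zeta$ of the same colour and class, different from those $h$ labels. A nonzero difference of two labels has fewer than $h$ prime factors in $\mathcal{L}$. Hence the $h+1$ labels are distinct modulo some $\ell\in\mathcal{L}$, which necessarily does not divide $M$. The next stage uses the class of $\zeta$ modulo $M\ell$.

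By (P) there are at least $N^{\gamma/2}$ choices of label at each step. This gives at least $N^{\gamma hS/2}$ sequences of labels. The list of the $S$ pairs $(\ell,\zeta\bmod\ell)$ has $O(N^{\gamma/4})$ possible values.

Given this list and $\omega$, there are only $O(1)$ sequences of labels. Indeed, suppose that the labels before a certain stage are known, and let $\zeta$ now denote a fixed representative of the class modulo $\ell$ selected at that stage. By the binomial theorem we know the alternating sum of $(p-\zeta)^{j}$ over this stage and the later ones, for $j\leq m$. All later labels are congruent to $\zeta$ modulo $\ell$. So, if $p_{1},\dots,p_{h}$ are the labels of this stage, we know
\[
\sum_{i=1}^{h}(-1)^{i-1}(p_{i}-\zeta)^{j}\pmod{\ell^{h}},\qquad h<j\leq2h.
\]
The Jacobian determinant of this system is
\[
\pm\frac{(2h)!}{h!}\prod_{i}(p_{i}-\zeta)^{h}\prod_{i<i'}(p_{i}-p_{i'}),
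\]
which is not divisible by $\ell$. By B\'ezout's theorem there are at most $m^{h}$ nonsingular solutions modulo $\ell$. By Hensel's lemma each has at most one lift modulo $\ell^{h}>N$. So there are at most $m^{h}$ possibilities at each stage.

The number of vectors $\omega$ is therefore at least $cN^{\gamma hS/2-\gamma/4}$. Since $\gamma hS/2\geq\gamma^{2}m^{2}/40$, the claim follows.

\emph{Step 3: chains of walks.} Put $K=\lfloor\eta k/m\rfloor-2$. Then
\begin{equation}\label{K}
K\geq\frac{\eta k}{2m},\qquad\delta N^{m(K+1)}\leq N^{-m}.
\end{equation}
Starting from a fixed left vertex, we join $K$ walks, of colours $(q_{i},I_{i})$, into a \emph{chain}.

Suppose that $i-1$ walks have been chosen, and let $D=\operatorname{lcm}(s,q_{1},\dots,q_{i-1})$. This integer has $N^{o(1)}$ divisors. Hence at most $N^{a-\tau+o(1)}$ integers $q$ satisfy $q/\gcd(q,D)\leq N^{a-\tau}$. At the current vertex $N^{a+o(1)}$ values of $q$ occur. So we can select a colour $(q_{i},I_{i})$ present there, with
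\[
q_{i}/\gcd(q_{i},D)>N^{a-\tau}.
\]
By Step 2, select $\Lambda$ walks of this colour with different power sums, and continue from each of them. We obtain $\Lambda^{K}$ chains, each determined by its sequence of power sums $\omega^{(1)},\dots,\omega^{(K)}$.

There are $O(N^{2K})$ sequences of colours and at most $N^{2k+o(1)}$ final vertices. So some family $\mathcal{F}$ of chains has common colours and a common final vertex, and
\begin{equation}\label{lower}
|\mathcal{F}|\geq\Lambda^{K}N^{-2K-2k-o(1)}.
\end{equation}

\emph{Step 4: an upper bound for $|\mathcal{F}|$.} For the colours of $\mathcal{F}$, put
\[
D_{i}=\operatorname{lcm}(s,q_{i+1},\dots,q_{K}),\qquad b_{i}=\frac{D_{i-1}}{D_{i}}=\frac{q_{i}}{\gcd(q_{i},D_{i})}.
\]
Then $b_{i}\leq N$, and by Step 3
\[
b_{1}\cdots b_{K}=D_{0}/s\geq N^{(a-\tau)K}.
\]
Hence at least $\tau K$ indices satisfy $b_{i}\geq N^{a-2\tau}$. Let $i$ be one of them.

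Consider two chains of $\mathcal{F}$ with the same first $i-1$ walks, and with power sums $\omega^{(l)}$ and $\tilde{\omega}^{(l)}$. Their remaining parts have the same displacement. By \eqref{displacement}, for $1\leq j\leq m$ there is an integer $t$ such that
\[
\sum_{l=i}^{K}\frac{\omega_{j}^{(l)}-\tilde{\omega}_{j}^{(l)}}{q_{l}^{j-1}}-\frac{t}{s^{j-1}}=O(\delta).
\]
The denominator of the left side divides $D_{0}^{j-1}\leq N^{m(K+1)}$. By \eqref{K}, the left side is zero for large $N$. Multiplying by $D_{i}^{j-1}$, we find
\[
\omega_{j}^{(i)}\equiv\tilde{\omega}_{j}^{(i)}\pmod{b_{i}^{j-1}}.
\]

On the other hand, the labels of the $i$-th walk lie in a fixed interval of length $N^{a}$. Expanding about a point of this interval shows that, once $\omega_{1}^{(i)},\dots,\omega_{j-1}^{(i)}$ are given, $\omega_{j}^{(i)}$ lies in an interval of length $O(N^{aj})$. The number of its possible values is then
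\[
O\big(1+N^{aj}b_{i}^{1-j}\big)=O\big(N^{1+2\tau m}\big).
\]
Thus, given the first $i-1$ walks, the number of possible $\omega^{(i)}$ is $O(N^{m+2\tau m^{2}})$. This is at most $\Lambda^{1/2}$ for large $N$, by the choice of $\tau$ and $m$.

At the other indices there are at most $\Lambda$ possibilities. Hence $|\mathcal{F}|\leq\Lambda^{K-\tau K/2}$. Comparing with \eqref{lower} and using \eqref{K}, we get
\[
\frac{\gamma^{4}m^{2}}{40000}=\frac{\tau\gamma^{2}m^{2}}{100}\leq2+\frac{2k}{K}\leq2+\frac{4m}{3\gamma}.
\]
The left side is at least $25m/\gamma$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mean}]
For $\nu=(q,p)$, let $v(\nu)\in\delta\mathbb{Z}^{m+1}$ be obtained by rounding down the coordinates of $(p^{j}/q^{j-1})_{0\leq j\leq m}$. The first two coordinates before rounding are $q$ and $p$, so $v$ is injective for large $N$.

By a \emph{graph} we shall mean a regular configuration of tuples $(y,z,q,p)$ with $y,z\in\delta\mathbb{Z}^{m+1}$, with $[y]\leq2k$, and with $z=y+\sigma v(\nu)$ for a fixed sign $\sigma$. Its \emph{weight} is
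\[
[\nu\mid y]+[\nu\mid z]=2[y,z]-[y]-[z].
\]
Suppose that the theorem fails for our $k$.

\emph{Step 1: there is a graph of weight at least $2+\eta$.} Let $r_{j}(y)$ be the number of representations $y=v(\nu_{1})+\dots+v(\nu_{j})$. For a solution of \eqref{system}, the two rounded sums differ by one of $O(1)$ vectors. By the Cauchy--Schwarz inequality, the number of solutions is $O(\|r_{k}\|_{2}^{2})$. So $\|r_{k}\|_{2}^{2}\geq N^{(2+\eta)k}$ along a sequence of $N$. Since $\|r_{0}\|_{2}=1$, there is $j<k$ with $\|r_{j+1}\|_{2}^{2}\geq N^{2+\eta}\|r_{j}\|_{2}^{2}$. Now
\[
\|r_{j+1}\|_{2}^{2}=\sum_{y,\nu}r_{j}(y)\,r_{j+1}(y+v(\nu)).
\]
Choose dyadic level sets $Y=\{H\leq r_{j}<2H\}$ and $Z=\{H'\leq r_{j+1}<2H'\}$ which contribute most to this sum. Let $E$ be the set of tuples with $y\in Y$ and $z=y+v(\nu)\in Z$. Then
\[
HH'|E|\geq N^{-o(1)}\|r_{j+1}\|_{2}^{2},\qquad H^{2}|Y|\leq\|r_{j}\|_{2}^{2},\qquad H'^{2}|Z|\leq\|r_{j+1}\|_{2}^{2}.
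\]
Thus $|E|^{2}\geq N^{2+\eta-o(1)}|Y||Z|$, and $|Y|\leq N^{2k}$. Lemma \ref{regular} gives the required graph.

\emph{Step 2: an extremal graph.} The vectors of brackets of graphs form a bounded set. This set is also closed. Indeed, given a convergent sequence of such vectors, take from the $i$-th graph one value of $N$, larger than the previous ones, at which all the terms $o(1)$ are less than $1/i$ in absolute value. Along a subsequence with constant sign, the selected sets form a graph with the limiting brackets.

We may therefore let $\lambda\geq2+3\gamma$ be the largest weight of a graph, and let $\mu$ be the least value of $[y]$ among graphs of weight $\lambda$. Call a graph \emph{extremal} if it has weight $\lambda$ and $[y]=\mu$. Let $A$ be the least value of $[q\mid y]$ among extremal graphs.

An extremal graph has $[z]\geq[y]$, for otherwise we could exchange $y$ and $z$. Hence
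\[
[q\mid y]+[p\mid y,q]=[\nu\mid y]\geq\lambda/2>1+\gamma.
\]
Apply Lemma \ref{walks} with $u=y$, $w=z$ and $s=1$. The minimum there must be its second term. So every extremal graph satisfies
\begin{equation}\label{extremal}
[p\mid z,q]\leq1+\gamma-[q\mid y]\leq1+\gamma-A.
\end{equation}

\emph{Step 3: parallelograms.} We use the commutativity of addition, as in Pl\"unnecke's graphs \cite{Plunnecke}. Fix an extremal graph with $[q\mid y]=A$. Consider the ordered pairs of its elements $(y,z,\nu)$ and $(y',z,\nu')$ with the same $z$, where $\nu'=(q',p')$. Since $[z]+2[\nu\mid z]=\lambda+\mu$, there are $N^{\lambda+\mu+o(1)}$ such pairs. Complete each to a parallelogram by
\[
z'=y+y'-z=y-\sigma v(\nu')=y'-\sigma v(\nu).
\]
Apply Lemma \ref{regular} with the variables $y,y',z,z',q,p,q',p'$. All brackets below refer to the resulting configuration $T$. From the original graph it inherits
\begin{equation}\label{inherited}
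\begin{gathered}
[y],[y']\leq\mu,\qquad[q\mid y],[q'\mid y']\leq A,\\
[p\mid z,q],[p'\mid z,q']\leq1+\gamma-A.
\end{gathered}
\end{equation}
Each of $(y,\nu')$ and $(y',\nu)$ determines $z'$. Therefore
\[
\lambda+\mu\leq[y]+[\nu'\mid y]+[\nu\mid z'],\qquad\lambda+\mu\leq[y']+[\nu\mid y']+[\nu'\mid z'].
\]
The images of $T$ under $(y,z',\nu')$ and $(y',z',\nu)$ are graphs. The sum of the two right sides is $[y]+[y']$ plus the weights of these graphs. Each weight is at most $\lambda$. It follows that $[y]=[y']=\mu$ and that both graphs are extremal. By \eqref{extremal},
\begin{equation}\label{opposite}
[p\mid z',q],[p'\mid z',q']\leq1+\gamma-A.
\end{equation}

\emph{Step 4: conclusion.} These statements are symmetric under the exchange of $(y,\nu)$ with $(y',\nu')$. So we may assume that $[q\mid y',q']\leq[q'\mid y,q]$. We have $[\nu,\nu'\mid y]=[\nu,\nu'\mid y']=\lambda$. Since $(y,\nu')$ determines $z'$, the chain rule together with \eqref{inherited} and \eqref{opposite} gives
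\begin{align*}
\lambda&\leq[q\mid y]+[q'\mid y,q]+[p'\mid y,q,q']+[p\mid z',q]\\
&\leq1+\gamma+[q'\mid y,q]+[p'\mid y,q,q'].
\end{align*}
Since $(y',\nu')$ determines $z$, we also have
\begin{align*}
\lambda&\leq[q'\mid y']+[q\mid y',q']+[p'\mid y',q,q']+[p\mid z,q]\\
&\leq1+\gamma+[q'\mid y,q]+[p'\mid y',q,q'].
\end{align*}

Now restrict $T$ to a fibre $q=s$. There $y'-y=\sigma v(s,p)-\sigma v(q',p')$, and the $j$-th coordinate of $v(s,p)$ is within $\delta$ of $s^{1-j}\mathbb{Z}$. So Lemma \ref{walks} applies with $u=y$, $w=y'$, the variables $q',p'$ and the sign $-\sigma$. It gives
\[
[q'\mid y,q]+\min\big\{[p'\mid y,q,q'],\,[p'\mid y',q,q']\big\}\leq1+\gamma.
\]
Hence $\lambda\leq2+2\gamma$, which contradicts $\lambda\geq2+3\gamma$.
\end{proof}

\section{Concluding remarks}

\begin{remark}
The exponent $(d-1)/2$ cannot be lowered, by the classical argument behind the lower bound in \cite{Hlawka}. Average $r^{-(d-1)/2}\mathcal{D}(r\Omega_{f})e(rg_{f}(n_{0}))$ smoothly over $R\leq r\leq2R$, for a fixed integer vector $n_{0}\neq0$. By Lemma \ref{asymptotic} the average tends to the finite sum of $a_{0}(n,f)|n|^{-(d+1)/2}$ over the $n$ with $g_{f}(n)=g_{f}(n_{0})$. These terms are nonzero and have the same argument.
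\end{remark}

\begin{remark}
For almost every oval in Corollary \ref{cor}(1), the normalized discrepancy $r^{-1/2}\mathcal{D}(r\Omega-x)$ is $O(r^{\varepsilon})$ uniformly in $x$. So the mixed norms of \cite{CGG} grow more slowly than any power of the dilation for every $p\leq+\infty$, with no assumption on the Fourier decay of the measure used to average in $r$.
\end{remark}

\begin{remark}
The proofs give $m=O(\eta^{-5})$ in Theorem \ref{mean} and $m_{0}=O(d^{5})$ in Theorem \ref{main}. We have not tried to reduce these values. For $d\geq3$ we have not proved uniformity in $x$.
\end{remark}

\begin{remark}
Hardy's conjecture for the disc and G\"otze's conjecture for ellipsoids are not settled here. Our proof uses support functions which depend linearly on the parameters and whose denominators are powers of linear forms. A real linear form vanishes in some direction, and this is why the families are defined piecewise. Ellipsoids would require an analogue of Theorem \ref{mean} for square roots of a generic quadratic form, where there are no denominators to clear.
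\end{remark}

\end{document}
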